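# UNIQUENESS OF THE GIANT COMPONENT ON FINITE TRANSITIVE GRAPHS

Claude

*Autonomous unpublished manuscript*

Let $G_n$ be connected transitive graphs of bounded degree whose order $N$ tends to infinity. It is shown that bond percolation on $G_n$ has at most one component of linear size, with probability tending to one uniformly in $p$, if and only if the diameter is $o(N/\log N)$. The sufficiency of this condition was conjectured by Alon, Benjamini and Stacey. Under the same condition, the density of the largest component converges, uniformly in $p$, to the percolation probability of the local limit, and above the critical probability all other components have $O(\log^2N)$ vertices. The proof combines an isoperimetric argument for general finite graphs with the recent theorem that transitive graphs do not percolate at criticality.

## 1. Introduction

For a finite graph $G$, let $G(p)$ be the random spanning subgraph in which the edges are open independently with probability $p$, and let $L_1\ge L_2$ be the orders of its two largest components. Alon, Benjamini and Stacey [2] proved that on expanders of bounded degree $L_2$ is sublinear with high probability, however $p$ is chosen. They conjectured ([2], Conjecture 1.1) that for transitive graphs the expansion hypothesis can be replaced by a very weak bound on the diameter. We prove this conjecture, and show that their bound is also necessary.

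**THEOREM 1.1.** *Let $G_n=(V_n,E_n)$ be connected finite transitive graphs of uniformly bounded degree, with $|V_n|\to\infty$. Then*
$$\sup_{0\le p\le 1}\mathbb P_p(L_2\ge a|V_n|)\to0\qquad\text{for every }a>0$$
*if and only if*
$$\operatorname{diameter}(G_n)=o(|V_n|/\log|V_n|).\tag{1}$$

Several parts of this picture were known. Easo and Hutchcroft [7] proved uniqueness for transitive graphs of bounded degree when a giant component is already present, with positive probability, at $(1-\varepsilon)p$. They pointed out that the critical case was open even for three-dimensional tori. Easo [6] showed that the giant component appears at the critical probability of the local limit, provided that no subsequence of the rescaled graphs converges to a circle. Very recently OpenAI [16] proved that infinite transitive graphs with $p_c<1$ do not percolate at $p_c$, using a connection inequality conjectured by Kozma and Nitzan [14]. These three results can be combined to give uniqueness for sequences that stay away from the circle.

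This leaves the long, thin graphs, which are the ones for which (1) matters. For these, even the existence of a giant component at some $p<1$ is a separate conjecture ([2], Conjecture 3.3). Hutchcroft and Tointon [12] proved it when the diameter is $O(|V_n|/\log^{a}|V_n|)$ for a certain universal constant $a$. We obtain $a=1$ in Corollary 4.3.

Our argument treats all geometries at once and does not use the theorems of [6, 7, 12]. It also gives the sizes of the components. The terms in the next statement are defined in Section 1.1.

**THEOREM 1.2.** *Let $G_n$ be as in Theorem 1.1, satisfy* (1), *and converge locally to $H$. Let $\theta$ and $p_c$ be the percolation probability and critical probability of $H$.*

(i) *We have $\sup_{p}\mathbb E_p\big|L_1/|V_n|-\theta(p)\big|\to0$.*

(ii) *For every $q>p_c$ there is a constant $\Lambda$ such that $\sup_{p\ge q}\mathbb P_p(L_2\ge M_n)\to0$, where $M_n$ is the least integer with $\Phi_n(M_n/2)\ge\Lambda\log|V_n|$. Always $M_n=O(\log^2|V_n|)$, and for expanders $M_n=O(\log|V_n|)$.*

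The order $\log^2|V_n|$ is attained by two-dimensional tori [10].

The starting point is the method of Diskin, Easo, Radhakrishnan, Sudakov and Tassion [4]. They showed that in supercritical percolation on an infinite transitive graph, a finite set touches the infinite components in many places. In Section 2 we adapt their argument to finite graphs, with explicit constants. In Section 3 we use it to show that large components grow and then merge. This gives a uniqueness theorem under a weak isoperimetric inequality, without transitivity. Section 4 deduces Theorem 1.2 and the sufficiency of (1), and Section 5 proves necessity.

### 1.1. Definitions and quoted results

All graphs are simple and connected, and only $H$ is infinite. We write $N=|V|$ and $D$ for the order and diameter of $G=(V,E)$, and often omit the subscript $n$. The ball of radius $r$ about $v$ is $B(v,r)$. For disjoint $S,T\subseteq V$, let $e(S,T)$ be the number of edges between them, and let $\lambda(S,T)$ be the largest number of edge-disjoint paths between them. The *isoperimetric profile* is the nondecreasing function
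$$\Phi(s)=\min\{e(F,V\setminus F):s\le|F|\le N-s\},\qquad 0<s\le\lfloor N/2\rfloor .$$
By Menger's theorem,
$$\lambda(S,T)\ge\Phi(s)\quad\text{whenever }|S|,|T|\ge s.\tag{2}$$

It is convenient to let the edges open at independent exponential times of mean 1. The graph $\omega_t$ of edges open at time $t$ is a copy of $G(1-e^{-t})$. Let $C_t(W)$ be the set of vertices joined to $W\subseteq V$ in $\omega_t$. The corresponding set in $G(p)$ is written $C(W)$. We use freely that $1-e^{-x}\ge x/2$ for $0\le x\le1$. We also use Chernoff's bound: a binomial variable of mean $\mu$ is at most $\mu/2$ with probability at most $e^{-\mu/8}$.

Let $H$ be an infinite transitive graph. We say that $G_n$ *converges locally* to $H$ if, for each $r$ and all large $n$, every ball of radius $r$ in $G_n$ is isomorphic, as a rooted graph, to the ball of radius $r$ in $H$. Every sequence as in Theorem 1.1 has a locally convergent subsequence. We write $\theta(p)$ for the probability that a given vertex lies in an infinite component of $H(p)$, and $p_c=\inf\{p:\theta(p)>0\}$. The function $\theta$ is right-continuous, being a decreasing limit of continuous increasing functions.

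We quote two results. The first is the linear case of a theorem of Tessera and Tointon ([17], Corollary 1.17; see also the introduction of [18]).

**THEOREM A.** *There is an absolute constant $c_0>0$ such that, in any connected locally finite transitive graph, if $|B(v,r)|\le c_0r^2$ for some $r\ge1$, then $|B(v,r')|\le c_0^{-1}(r'/r)|B(v,r)|$ for all $r'\ge r$.*

**THEOREM B.** *Let $H$ be an infinite connected locally finite transitive graph of superlinear volume growth. Then $p_c<1$* [5], *and $\theta(p_c)=0$* ([16], Theorem 1.1).

The equality $\theta(p_c)=0$ is from a recent preprint, which is accompanied by a formalization in Lean. We use it only to handle $p$ near $p_c$ in Theorems 1.1 and 1.2(i), and at the end of Section 5. Theorem 1.2(ii), Corollary 4.3 and Sections 2 and 3 do not depend on it.

## 2. Contacts with large components

Let $S,T\subseteq V$ be disjoint and let $m\in\mathbb N$. Given a spanning subgraph $\omega$, call a vertex $v\notin S$ *good* if its component in $\omega-S$ has at least $m$ vertices or meets $T$. A *contact* is an edge of $G$, open or not, that joins $S$ to a good vertex. Let $X_t(S,T,m)$ be the number of contacts in $\omega_t$. It does not depend on the states of the edges meeting $S$.

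We say that $G$ has *property $\mathcal P(t,m,K)$* if, for every integer $k\ge0$ and all disjoint $S,T$,
$$\lambda(S,T)\ge Kk\quad\Longrightarrow\quad\mathbb P(X_t(S,T,m)\ge k)\ge\tfrac12 .$$
The property persists if $t$ is increased or $m$ is decreased.

**PROPOSITION 2.1.** *Let $t>0$, $0<\sigma\le1$, $0<\beta\le\sigma\min(t,1)$ and $b,m\in\mathbb N$. Suppose that every path $W$ on $b$ vertices satisfies*
$$\mathbb P(|C_t(W)|<m)\le\delta:=(\beta/16)^{2/\sigma}.\tag{3}$$
*Then $G$ has property $\mathcal P((1+3\sigma)t,m,K)$ with $K=(9/\beta)^{b+2}$.*

Both steps of the proof follow [4], where the second step is traced to Hutchcroft [11]. We replace infinity by the good vertices, and we use segments of edge-disjoint paths as seeds where [4] uses balls. What matters later is that $K$ is explicit and independent of $m$. Put
$$\eta=\sigma t\ge\beta,\qquad \ell=\lceil(8/\beta)(2/\beta)^b\rceil .$$

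**LEMMA 2.2.** *Under the hypotheses of Proposition 2.1, if $j\in\mathbb N$ and $\lambda(S,T)\ge(\ell+1)j$, then $\mathbb P(X_{t+2\eta}(S,T,m)\ge j)\ge e^{-\eta j/2}$.*

PROOF. Realize $\omega_{t+2\eta}$ as the union of independent subgraphs $\omega,\xi,\zeta$, distributed as $\omega_t,\omega_\eta,\omega_\eta$. Fix $(\ell+1)j$ edge-disjoint paths from $S$ to $T$, each meeting $S$ only in its first vertex.

We grow a set $R\subseteq V\setminus S$ in rounds, starting from $R=T$ and stopping when $e(S,R)\ge j$ or a round fails. Each round uses up $\ell$ of the paths, and each successful round increases $e(S,R)$. At the start of every round the following will hold:

(a) every vertex of $R$ is good in $\omega\cup\xi\cup\zeta$;

(b) $\omega$ has been examined only on edges meeting $R$, $\xi$ only on edges inside $R$, and $\zeta$ only on paths already used.

Property (a) will also hold after the last successful round, and there are at most $j$ rounds. So it suffices to show that each round succeeds with conditional probability at least $1-\beta/4$, which is at least $e^{-\eta/2}$.

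Fix $R$ with $e(S,R)<j$, and put $U=V\setminus(S\cup R)$. For $W\subseteq U$, let $C^U(W)$ be the set of vertices joined to $W$ by paths of $\omega$ inside $U$. Consider the events
$$I(W)=\{\text{no edge of }G\text{ joins }C^U(W)\text{ to }S\},$$
$$J_\omega(W)=\{|C^U(W)|<m\text{ and no edge of }\omega\text{ joins }C^U(W)\text{ to }R\},$$
and let $J_\xi(W)$ be the same as $J_\omega(W)$, but with "no edge of $\xi$" in place of "no edge of $\omega$." All three events shrink as $W$ grows. We compute their probabilities with $R$ fixed and with no conditioning. By (b), for $I$ and $J_\xi$ these are also the conditional probabilities given the earlier rounds.

Let $W\subseteq U$ be a path on $b$ vertices. The events $I(W)$ and $J_\omega(W)$ are decreasing in $\omega$, and together they imply that fewer than $m$ vertices are joined to $W$ in $\omega$. By Harris's inequality and (3), the product of their probabilities is at most $\delta$. Moreover, with $Y=e(C^U(W),R)$, Jensen's inequality gives
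$$\mathbb P(J_\xi(W))=\mathbb E\big[\mathbf 1_{\{|C^U(W)|<m\}}e^{-\sigma tY}\big]\le\mathbb P(J_\omega(W))^\sigma .$$
Hence
$$\mathbb P(I(W))\le\delta^{1/2}\quad\text{or}\quad\mathbb P(J_\xi(W))\le\delta^{\sigma/2}.\tag{4}$$

At most $\ell(j-1)$ paths have been used, and at most $j-1$ begin with an edge from $S$ to $R$. Choose $\ell$ of the others. Each begins $v_0v_1\cdots v_{h+1}$, where $h\ge1$, $v_0\in S$, $v_1,\dots,v_h\in U$ and $v_{h+1}\in R$. We claim that $v_1\cdots v_{h+1}$ has a subpath $Q$, which we call its *seed*, with at most $b$ edges, such that the set $W=V(Q)\cap U$ satisfies
$$\mathbb P(I(W))\le\delta^{1/2},\quad\text{and either }Q\text{ ends in }R\text{ or }\mathbb P(J_\xi(W))\le\delta^{\sigma/2}.\tag{5}$$
If $h\le b$, take $Q=v_1\cdots v_{h+1}$. Otherwise put $W_i=\{v_i,\dots,v_{i+b-1}\}$ for $1\le i\le h-b+1$. Let $i$ be the largest index with $\mathbb P(I(W_i))\le\delta^{1/2}$, which exists because $I(W_1)$ is impossible. Take $Q=v_i\cdots v_{i+b}$. Either $Q$ ends in $R$, or $W\supseteq W_{i+1}$ and the second alternative in (4) holds for $W_{i+1}$. This proves the claim.

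Now examine $\zeta$ on the $\ell$ seeds. They are edge-disjoint, so the probability that none is contained in $\zeta$ is at most
$$(1-(\beta/2)^b)^\ell\le e^{-8/\beta}\le\beta/8 .$$
If some seed is contained in $\zeta$, take the first such seed $Q$, with its set $W$. Reveal $C^U(W)$, and reveal $\xi$ on the edges between $C^U(W)$ and $R$. The round succeeds if $I(W)$ does not occur and, in case $Q$ does not end in $R$, neither does $J_\xi(W)$. By (5), this last stage fails with probability at most $2\delta^{\sigma/2}=\beta/8$.

After a success, add $C^U(W)$ to $R$. This set is connected in $\omega\cup\zeta$, and it either has at least $m$ vertices or is joined to $R$ by an edge of $\xi\cup\zeta$. So (a) is preserved, as is (b). Since $I(W)$ did not occur, $e(S,R)$ has increased. □

PROOF OF PROPOSITION 2.1. Let $k\ge1$ and $\lambda(S,T)\ge Kk$. Put $j=\lceil8k/\beta\rceil$, so that $(\ell+1)j\le Kk$. Put $t'=t+2\eta$ and $t''=t+3\eta$. Let $Z\supseteq T$ be the set of good vertices in $\omega_{t'}$, let $C=C_{t''}(S)$, and let $\mathcal F$ be the event that $C\cap Z=\varnothing$. We estimate the probability of
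$$\mathcal F'=\mathcal F\cap\{e(C,Z)\ge j\}$$
in two ways.

For a fixed set $F\supseteq S$ disjoint from $T$, the event $\mathcal F\cap\{C=F\}$ depends only on the edges meeting $F$. It is therefore independent of $X_{t'}(F,T,m)$. A vertex that is good for $(F,T)$ is good for $(S,T)$, and $\lambda(F,T)\ge\lambda(S,T)$. Applying Lemma 2.2 to $(F,T)$ and summing over $F$ gives
$$\mathbb P(\mathcal F')\ge e^{-\eta j/2}\,\mathbb P(\mathcal F).$$

Next condition on $\omega_{t'}$, and on the states at time $t''$ of the edges not meeting $Z$. This determines the set $C'$ of vertices joined to $S$ in $\omega_{t''}-Z$. On $\mathcal F'$ we have $C=C'$, so there are at least $j$ edges from $C'$ to $Z$, and all of them are still closed at time $t''$. Hence $\mathbb P(\mathcal F')\le e^{-\eta j}$. The two estimates give $\mathbb P(\mathcal F)\le e^{-\eta j/2}$.

Let $X=X_{t''}(S,T,m)$. If $\mathcal F$ fails, take a path of $\omega_{t''}$ from $S$ to $Z$. The edge by which it last leaves $S$ is an open contact in $\omega_{t''}$. The probability that no contact is open is $\mathbb Ee^{-t''X}$, so this is at most $\mathbb P(\mathcal F)$. Since $t''\le4t$ and $\eta j/2\ge4k\max(t,1)$, Markov's inequality gives
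$$\mathbb P(X\le k-1)\le e^{4t(k-1)-\eta j/2}\le e^{-4}.\qquad\square$$

A component with many contacts should have absorbed a fixed proportion of the large components it touches. The next lemma makes this precise. As in the sprinkling argument of Ajtai, Komlós and Szemerédi [1], the number of large components is played off against the size of a cut.

**LEMMA 2.3.** *Suppose that $G$ has property $\mathcal P(t,m,K)$. Let $u>t$, let $W,T\subseteq V$ with $W\neq\varnothing$, and put $C=C_u(W)$. For every integer $k\ge0$ and real $x\ge0$,*
$$\mathbb P\Big(\lambda(C,T\setminus C)\ge Kk,\ \ \frac{|C|}m+|C\cap T|\le x\Big)\le2\,\mathbb P\big(\mathrm{Bin}(k,1-e^{t-u})\le x\big).$$

PROOF. Call a component of $\omega_t$ *marked* if it has at least $m$ vertices or meets $T$. Let $\mathcal E$ be the event that $C$ contains at most $x$ marked components and is joined by at least $k$ edges of $G$ to marked components outside $C$.

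Suppose that $F$ satisfies the two inequalities imposed on $C$ in the statement. The event $\{C=F\}$ is independent of $X_t(F,T\setminus F,m)$, and on this event every component of $\omega_t-F$ is a component of $\omega_t$. Thus $\mathbb P(\mathcal E\mid C=F)\ge1/2$. It remains to bound $\mathbb P(\mathcal E)$.

Condition on $\omega_t$ and grow $C$ from $C_t(W)$. At each step test an untested edge leaving the current set. If it is open at time $u$, add the component of $\omega_t$ at its other end. Call the test a *trial* if that component is marked. The trials, extended by dummy trials once the process stops, succeed independently with probability $1-e^{t-u}$. Each genuine success adds a new marked component, and each edge from $C$ to a marked component outside $C$ is a failed trial. So on $\mathcal E$ there are at least $k$ genuine trials, and at most $x$ of the first $k$ succeed. □

**COROLLARY 2.4.** *In the same setting, let $1\le s\le s'$ be integers with $ss'\le N/2$, and put $k=\lfloor\Phi(s)/K\rfloor$. Then*
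$$\mathbb P(s\le|C_u(W)|\le s')\le4\,\mathbb P\big(\mathrm{Bin}(k,1-e^{t-u})\le s'/m\big).$$
*If $s'<m$, the right-hand side equals $4e^{-(u-t)k}$.*

PROOF. Let $T$ be a uniformly random set of $s$ vertices, independent of the percolation. Given that $s\le|C|\le s'$, it misses $C$ with probability at least $1/2$, and then $\lambda(C,T)\ge Kk$ by (2). Apply Lemma 2.3 with $x=s'/m$ and average over $T$. □

## 3. Uniqueness from an isoperimetric inequality

Say that a sequence $G_n$ *percolates locally* at $p$ if the following holds. For each $\delta>0$ there is $b$ such that, for each $m$ and all large $n$, every path $W$ on $b$ vertices in $G_n$ satisfies $\mathbb P_p(|C(W)|<m)\le\delta$. No transitivity is assumed in this section.

**THEOREM 3.1.** *Let $G_n$ have maximum degree at most $\Delta$, with $N\to\infty$. Suppose that, for some $\kappa>0$ and $0<\alpha\le1$,*
$$\Phi_n(s)\ge\kappa\min(s^\alpha,f_n)\quad\text{for }1\le s\le \lfloor N/2\rfloor,\qquad\text{where }f_n/\log N\to\infty .$$
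*Suppose that $G_n$ percolates locally at $p_0$, and let $0<p_0<q<1$. Then there are $c,\Lambda>0$ such that, if $M_n$ is the least integer with $\Phi_n(M_n/2)\ge\Lambda\log N$, then*
$$\sup_{p\ge q}\mathbb P_p(L_2\ge M_n)\to0.\tag{6}$$
*Moreover, for all large $n$, all $p\ge q$, all $v\in V_n$ and all integers $1\le s<M_n$,*
$$\mathbb P_p(s\le|C(v)|<M_n)\le c^{-1}e^{-c\Phi_n(s)}.\tag{7}$$

The hypothesis concerns only components of bounded order. We first pass to any order for which the isoperimetric inequality is polynomial, keeping $K$ bounded. As in the proof of the locality conjecture in [8], we go through a sequence of scales and spend a summable amount of time on them.

**LEMMA 3.2.** *Given $\alpha,t_*,\varepsilon\in(0,1]$ and $\kappa>0$, there is $\delta>0$ such that for every $b$ there are $m_0$ and $K$ with the following property. Let $M\ge m_0$ be an integer, and let $G$ satisfy $N\ge2M^3$ and $\Phi(s)\ge\kappa s^\alpha$ for $1\le s\le M$. Suppose that $t\ge t_*$ and that $\mathbb P(|C_t(W)|<m_0)\le\delta$ for every path $W$ on $b$ vertices. Then $G$ has property $\mathcal P((1+\varepsilon)t,M,K)$.*

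PROOF. Put $\sigma=\varepsilon/20$, $\beta=\sigma t_*$, $\delta=(\beta/16)^{2/\sigma}$ and $\gamma=\alpha/4$. By Proposition 2.1, $G$ has property $\mathcal P((1+3\sigma)t,m_0,K')$ with $K'=(9/\beta)^{b+2}$. Put $t_0=(1+4\sigma)t$. For $|W|<m_0$, Corollary 2.4 with $s=|W|$ and $s'=m_0-1$ gives
$$\mathbb P(|C_{t_0}(W)|<m_0)\le4\exp\big(-\beta\lfloor\kappa|W|^\alpha/K'\rfloor\big).$$
The probability is zero for larger $W$. So there is $b_1$, *independent of $m_0$*, such that it is at most $\exp(-|W|^\gamma)$ for every set $W$ with $|W|\ge b_1$. From now on $m_0$ is taken large in terms of $b_1$ and the given constants.

Define
$$m_{i+1}=\lceil m_i^{1+\gamma}\rceil,\qquad\sigma_i=(\log m_i)^{-\gamma/4},\qquad t_{i+1}=(1+4\sigma_i)t_i,$$
and let $J$ be the first index with $m_J\ge M$. The $\sigma_i$ decay geometrically, so $\prod_i(1+4\sigma_i)\le1+4\sigma$ when $m_0$ is large. Also $m_{i+1}\le m_i^2$ and $m_{i+1}^\gamma\ge m_i^\gamma+1$. We prove by induction that, for $i\le J$ and $|W|\ge b_1$,
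$$\mathbb P(|C_{t_i}(W)|<m_i)\le e^{-|W|^\gamma}+\sum_{1\le h\le i:\ m_h>|W|}e^{-m_h^\gamma}\le3e^{-|W|^\gamma}.\tag{8}$$
The second inequality holds because successive terms of the sum fall by a factor of at least $e$. The case $i=0$ has just been proved.

Suppose that (8) holds for some $i<J$. Put $\beta_i=\sigma_it_*$ and $b'=\lceil\sqrt{\log m_i}\,\rceil\ge b_1$. For large $m_0$,
$$3\exp\big(-(\log m_i)^{\gamma/2}\big)\le(\beta_i/16)^{2/\sigma_i},$$
since the logarithm of the right-hand side is $-O((\log m_i)^{\gamma/4}\log\log m_i)$. So Proposition 2.1 applies to paths on $b'$ vertices, and gives property $\mathcal P((1+3\sigma_i)t_i,m_i,K_i)$ with
$$K_i=(9/\beta_i)^{b'+2}=\exp\big(O(\sqrt{\log m_i}\,\log\log m_i)\big).$$

Apply Corollary 2.4 with $s=m_i$, $s'=m_{i+1}$ and $u=t_{i+1}$, noting that $ss'\le M^3\le N/2$. The binomial variable has mean at least
$$\lfloor\kappa m_i^{4\gamma}/K_i\rfloor\,\beta_i/2\ge m_i^{3\gamma},$$
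whereas $m_{i+1}/m_i\le2m_i^\gamma$. By Chernoff's bound,
$$\mathbb P(m_i\le|C_{t_{i+1}}(W)|\le m_{i+1})\le4\exp(-m_i^{3\gamma}/8)\le\exp(-m_{i+1}^\gamma).$$
If $|C_{t_{i+1}}(W)|<m_{i+1}$, then either this event occurs or $|C_{t_i}(W)|<m_i$. This proves (8) for $i+1$ when $|W|<m_{i+1}$, and for larger $W$ there is nothing to prove.

Finally, choose $b_2\ge b_1$ with $3\exp(-b_2^\gamma)\le\delta$. By (8) and Proposition 2.1, $G$ has property $\mathcal P((1+3\sigma)t_J,m_J,K)$ with $K=(9/\beta)^{b_2+2}$. This suffices, because $m_J\ge M$ and $(1+4\sigma)^3\le1+\varepsilon$. □

We next show that the large components merge. Each of them meets the others at a rate proportional to the isoperimetric profile, so their number decays exponentially at that rate. This is where $\log N$ enters, much as it does in the connectivity of random subgraphs of highly edge-connected graphs [13].

**LEMMA 3.3.** *Fix $t,K,\tau>0$. Let $G_n$ have maximum degree at most $\Delta$, with $N\to\infty$. Let $M\le(\log N)^{O(1)}$ be an integer, and put $h=\lceil\sqrt{\log N}\,\rceil$. Suppose that $G_n$ has property $\mathcal P(t,M,K)$, and that*
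$$\tau\lfloor\Phi(M/2)/K\rfloor\ge12\log N,\qquad \Phi(h)/\log\log N\to\infty.\tag{9}$$
*Then the probability that $\omega_u$ has two components of order at least $M$ tends to $0$, uniformly in $u\ge t+4\tau$.*

PROOF. Call a component *large* if it has at least $M$ vertices. Since $\Phi(M/2)\le\Delta M$, we have $M\ge h$ for large $n$.

A *birth* is the opening of an edge that joins two components, neither of them large, into a large one. One of the two has order in $[M/2,M)$. By Corollary 2.4 and (9), the expected rate of births at any time $z\ge t+\tau$ is at most
$$\Delta\sum_v\mathbb P(M/2\le|C_z(v)|<M)\le4\Delta N\cdot N^{-12}\le N^{-2}.$$

Fix a set $T$ with $1\le|T|\le M$, and put $k_T=\lfloor\Phi(|T|)/K\rfloor$. Let $Y_T(z)$ be the number of large components of $\omega_z$ that miss $T$. It can increase only at a birth, and then by one. It decreases by one when an opening edge joins a large component that misses $T$ to another component that is large or meets $T$. The number of such edges is at least
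$$\tfrac12\sum_FX_z(F,T,M),$$
where the sum is over the large components $F$ that miss $T$.

The event that a given set $F$ is a component is independent of $X_z(F,T,M)$. By (2) and property $\mathcal P$, this variable has mean at least $k_T/2$. Closed edges open at rate 1, so for $z\ge t+\tau$,
$$\frac d{dz}\mathbb EY_T(z)\le N^{-2}-\frac{k_T}4\,\mathbb EY_T(z),$$
and hence
$$\mathbb EY_T(z+\tau)\le e^{-\tau k_T/4}\,\mathbb EY_T(z)+\tau N^{-2}.\tag{10}$$

We use three consecutive time intervals of length $\tau$, ending at $u$. First take $|T|=M$ and $z=u-3\tau$. By (9) and (10), $\mathbb EY_T(u-2\tau)\le1$. At most $M$ components meet $T$, so the expected total number of large components at time $u-2\tau$ is at most $M+1$.

Now that there are so few large components, a much smaller $T$ will do. For every $T$ with $|T|=h$, (9) and (10) give
$$\mathbb EY_T(u-\tau)\le(M+1)e^{-\tau\lfloor\Phi(h)/K\rfloor/4}+\tau N^{-2}\to0.\tag{11}$$

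Take a maximal family of vertex-disjoint subtrees of $G_n$, each with $h$ vertices. Every vertex is within distance $h$ of one of them, so there are at least $N/(h\Delta^{h+1})=N^{1-o(1)}$ trees. By (11) and Markov's inequality, with probability tending to 1, at least half of the trees meet every large component of $\omega_{u-\tau}$.

Given $\omega_{u-\tau}$, these trees are completely open at time $u$ independently, each with probability at least $(1-e^{-\tau})^h=N^{-o(1)}$. So with probability tending to 1 one of them is, and then all the large components of $\omega_{u-\tau}$ have merged. The probability of a birth in the last interval is at most $\tau N^{-2}$. None of these estimates depends on $u$. □

PROOF OF THEOREM 3.1. Put $M^*=\lceil(\log N)^{2/\alpha}\rceil$. For large $n$,
$$\Phi(s)\ge(\kappa/2)s^{\alpha/2}\qquad\text{for }1\le s\le M^*.\tag{12}$$
Choose $t,\tau>0$ with $p_0<1-e^{-t}$ and $1-e^{-t-4\tau}\le q$. Apply Lemma 3.2, starting at the time corresponding to $p_0$. It gives a constant $K$ such that $G_n$ has property $\mathcal P(t,M^*,K)$ for all large $n$.

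Put $\Lambda=13K/\tau$. Then $M_n=O((\log N)^{1/\alpha})$, so $M_n\le M^*$ for large $n$, and (9) holds with $M=M_n$. Lemma 3.3 gives (6), and Corollary 2.4 with $s'=M_n-1$ gives (7). The case $p=1$ is trivial. □

Let $Y$ be the number of vertices in components of order at least $M$. Changing one edge changes $Y$ by at most $2M$, so the Efron–Stein inequality gives $\operatorname{Var}Y\le\Delta NM^2$. Also $|L_1-Y|\le M$ unless $L_2\ge M$. Therefore
$$\mathbb E_p\Big|\frac{L_1}N-\frac1N\sum_v\mathbb P_p(|C(v)|\ge M)\Big|\le\mathbb P_p(L_2\ge M)+\frac MN+M\sqrt{\frac\Delta N}.\tag{13}$$

When $p$ is close to 1, no assumption of local percolation is needed.

**THEOREM 3.4.** *Given $\Delta$, $\kappa>0$, $0<\alpha\le1$ and $a<1$, there is $p<1$ with the following property. If $G_n$ has maximum degree at most $\Delta$, $N\to\infty$, and $\Phi(s)\ge\kappa\min(s^\alpha,\log N)$ for $1\le s\le\lfloor N/2\rfloor$, then $\mathbb P_p(L_1\ge aN)\to1$.*

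PROOF. Inequality (12) still holds. Apply Lemma 3.2 with $t_*=\varepsilon=b=1$. Every vertex lies in a tree on $m_0$ vertices, so the hypothesis of the lemma holds for any $t\ge1$ with $m_0e^{-t}\le\delta$. Thus $G_n$ has property $\mathcal P(2t,M^*,K)$ for large $n$.

Since $\Phi(M^*/2)\ge\kappa\log N$, (9) holds for $M=M^*$ and a large constant $\tau$. Fix an integer $s$ with $\kappa s^\alpha\ge K$. By Corollary 2.4, for $u>2t$ and large $n$,
$$\mathbb P(|C_u(v)|<M^*)\le se^{-u}+4e^{-(u-2t)}.$$
Choose $u\ge2t+4\tau$ so that this is less than $(1-a)/2$. Lemma 3.3 and (13) give the result for $p=1-e^{-u}$. □

### 3.1. Remarks

- Expansion alone does not give (6). Krivelevich, Lubetzky and Sudakov [15] construct regular expanders, with girth exceeding any prescribed constant, for which $L_2\ge N^{1-\varepsilon}$.
- On the other hand, consider $d$-regular graphs with a fixed positive expansion constant and girth tending to infinity. By Lemma 4.2 below, they percolate locally at every $p>1/(d-1)$. So $L_2=O(\log N)$ with high probability at every such $p$, as anticipated in Section 2.1 of [2].
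- For infinite graphs, $p_c<1$ has recently been deduced from isoperimetric hypotheses alone; see [9] and the references there. Theorem 3.4 is a statement of the same kind for finite graphs.

## 4. Transitive graphs

Put $A=N/D$, which we think of as the size of a cross-section of $G$. Condition (1) says that $A/\log N\to\infty$. The following estimates are known [18], and we include their short derivation from Theorem A.

**LEMMA 4.1.** *There is an absolute constant $\kappa>0$ such that every finite transitive graph satisfies, for integers $1\le r\le D$ and for $1\le s\le\lfloor N/2\rfloor$,*
$$\kappa\min(r^2,rA)\le|B(v,r)|\le3rA,\qquad\Phi(s)\ge\kappa\min(\sqrt s,A).$$

PROOF. The lower bound on balls is Theorem A with $r'=D$. For the upper bound, place at least $D/(3r)$ disjoint balls along a geodesic of length $D$.

For the last inequality we use the argument of Coulhon and Saloff-Coste [3]. Let $1\le|F|\le N/2$, and let $r$ be least with $|B(v,r)|\ge2|F|$. By the bound on balls, $r=O(\max(\sqrt{|F|},|F|/A))$.

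Let $g$ be a uniform random automorphism and $y$ an independent uniform vertex of $B(v,r)$. With probability at least $|F|/(2N)$ we have $gv\in F$ and $gy\notin F$. In that case $g$ maps one of the first $r$ vertices of a fixed geodesic from $v$ to $y$ to a vertex of $F$ with a neighbor outside $F$. This has probability at most $r\,e(F,V\setminus F)/N$. Hence $e(F,V\setminus F)\ge|F|/(2r)$, as required. □

In particular, if $G_n$ converges locally to $H$ and $A\to\infty$, then $H$ has at least quadratic growth, and Theorem B applies to it.

**LEMMA 4.2.** *If $G_n$ converges locally to $H$ and $\theta(p)>0$, then $G_n$ percolates locally at $p$.*

PROOF. We first work in $H$. Given $\delta$, choose $j$ with $(1-\theta(p))^j\le\delta/2$, and then $s$ with $\mathbb P_p(s\le|C(v)|<\infty)\le\delta/(2j)$. Put $b=j|B(v,2s)|$.

Any set $W$ of $b$ vertices contains $j$ vertices at pairwise distances greater than $2s$. The events $|C(v)|\ge s$ for these vertices are independent, so one of them occurs with probability at least $1-\delta/2$. Hence $C(W)$ is infinite with probability at least $1-\delta$.

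When $W$ is a path, the event $|C(W)|<m$ is determined inside a ball of radius $b+m$. So its probability is also at most $\delta$ in $G_n$, for all large $n$. □

PROOF OF THEOREM 1.2. Let $p_c<q<1$. By Lemmas 4.1 and 4.2, Theorem 3.1 applies with $\alpha=1/2$, $f_n=A$ and any $p_0\in(p_c,q)$. This proves (ii). The bounds on $M_n$ follow from Lemma 4.1 and from the definition of an expander.

For (i), fix $s$ and put $\varepsilon_s=c^{-1}e^{-c\kappa\sqrt s}$. By (7), $\mathbb P_p(s\le|C(v)|<M_n)\le\varepsilon_s$ for all $p\ge q$ and all large $n$. Since $M_n\to\infty$, local convergence shows that in $H$ we have $\mathbb P_p(s\le|C(v)|<\infty)\le\varepsilon_s$ as well. For large $n$, the probability that $|C(v)|\ge s$ is the same in $G_n$ and in $H$. Therefore
$$\sup_{p\ge q}\big|\mathbb P_p(|C(v)|\ge M_n)-\theta(p)\big|\le\varepsilon_s$$
for large $n$. As $s$ is arbitrary, (6) and (13) give the convergence in (i) uniformly over $p\ge q$.

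For $p\le q$ we have $\mathbb E_pL_1\le s+N\,\mathbb P_q(|C(v)|\ge s)$ for every $s$, and so
$$\limsup_{n}\ \sup_{p\le q}\ \mathbb E_pL_1/N\le\theta(q).\tag{14}$$
The upper limit of the supremum in (i) is thus at most $2\theta(q)$. Let $q\downarrow p_c$. Then $\theta(q)\to\theta(p_c)=0$ by Theorem B. □

PROOF OF SUFFICIENCY IN THEOREM 1.1. It is enough to consider a subsequence converging locally to some $H$. Let $p_c<q<1$. Use Theorem 1.2(ii) for $p\ge q$, and use (14) with Markov's inequality for $p\le q$. This gives
$$\limsup_n\ \sup_p\ \mathbb P_p(L_2\ge aN)\le\theta(q)/a .$$
Again let $q\downarrow p_c$. □

Theorem 3.4 and Lemma 4.1 give the following result, which contains Conjecture 3.3 of [2].

**COROLLARY 4.3.** *Let $G_n$ be transitive graphs of bounded degree, with $N\to\infty$ and $D=O(N/\log N)$. For every $a<1$ there is $p<1$ such that $\mathbb P_p(L_1\ge aN)\to1$.*

## 5. Graphs of large diameter

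We now prove that (1) is necessary. Suppose that it fails. After passing to a subsequence, we may assume that
$$A\le\Lambda\log N$$
for a constant $\Lambda$, that $G_n$ converges locally to some $H$, and that $A$ is either bounded or tends to infinity. Throughout this section $n$ is large.

Put $\ell=\lfloor D/10\rfloor$. Call a component *long* if it contains two vertices at distance at least $\ell$ in $G_n$. We first find two long components, and then show that long components have linear order.

**LEMMA 5.1.** *There are $\rho>0$ and $p_n\in(0,1)$ such that $G_n(p_n)$ has two long components with probability at least $\rho$. Every limit point $p$ of the sequence $p_n$ satisfies $\theta(p)>0$.*

PROOF. Fix vertices $o,o'$ at distance $D$. Let $\mathcal R$ be the event that an open path joins the spheres of radii $3\ell$ and $5\ell$ about $o$. It depends only on the edges in the annulus between them. Choose $p_n$ so that $\mathcal R$ has probability $1/2$.

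Let $\mathcal E_x$ be the event that $B(x,2\ell)$ contains an open path whose ends are at distance $\ell$. Take a maximal set of vertices at pairwise distances greater than $\ell$. By Lemma 4.1, a ball of radius $\lfloor\ell/2\rfloor$ has at least $\kappa N/30$ vertices, so this set has at most $30/\kappa$ elements.

If $\mathcal R$ occurs, the crossing path starts within distance $\ell$ of some element $x$ of the set, and then $\mathcal E_x$ occurs. By transitivity, $\mathbb P_{p_n}(\mathcal E_x)\ge\kappa/60$ for every $x$. The events $\mathcal E_o$, $\mathcal E_{o'}$ and $\mathcal R^c$ are independent, and together they produce two different long components. So we may take $\rho=\frac12(\kappa/60)^2$.

Now fix $s$, and put $\pi_n=\mathbb P_{p_n}(|C(v)|\ge s)$. At least $\ell$ of the spheres about $o$ with radii in $[3\ell,5\ell]$ have at most $N/\ell\le11A$ vertices. Choose at least $\ell/(3s)$ of these whose radii differ pairwise by more than $2s$.

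For each chosen sphere, consider the event that all its vertices lie in components of order less than $s$. These events are independent, each has probability at least $(1-\pi_n)^{11A}$ by Harris's inequality, and each rules out $\mathcal R$. Hence
$$\frac12\le\exp\Big(-\frac\ell{3s}(1-\pi_n)^{11A}\Big).$$
It follows that $(1-\pi_n)^{11A}\le3s/\ell\le N^{-1/2}$, and so $\pi_n\ge1-e^{-1/(22\Lambda)}$. Let $n\to\infty$ along a subsequence with $p_n\to p$, and then let $s\to\infty$. This gives $\theta(p)\ge1-e^{-1/(22\Lambda)}$. □

**LEMMA 5.2.** *Suppose that $A\to\infty$, and let $p_c<q<1$. There is $a>0$ such that, uniformly in $q\le p<1$, the probability that $G_n(p)$ has a long component with at most $aN$ vertices tends to $0$.*

PROOF. Put $M=\lceil A^3\rceil$. By Lemma 4.1, $\Phi(s)\ge(\kappa/2)s^{1/3}$ for $1\le s\le M$. Choose $t$ with $p_c<1-e^{-t}<q$. By Lemmas 4.2 and 3.2, $G_n$ has property $\mathcal P(t,M,K)$ for a constant $K$. If $p=1-e^{-u}\ge q$, then $1-e^{t-u}\ge\pi$ for a constant $\pi>0$.

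Put $w=\lceil A\rceil$, $\mu=|B(v,w)|$ and $j=\lfloor\ell/(3w)\rfloor$. Lemma 4.1 gives $\kappa wA\le\mu\le M$. Since $j\ge D/(40w)$, we have $N/\mu\le40j/\kappa$. Put
$$a'=\min\Big(\frac1{16},\frac\pi{50K}\Big),\qquad a=\frac{\kappa a'}{40},$$
so that $aN/\mu\le a'j$.

Let $T$ contain each vertex with probability $1/\mu$, independently of the other vertices and of the percolation. Fix $v$, and condition on a value of $C=C_u(v)$ that is long and has at most $aN$ vertices. Being connected, $C$ contains $j$ vertices at pairwise distances at least $3w$. The balls of radius $w$ about them are disjoint, and they meet $T$ independently, each with probability at least $1-1/e$. Also $\mathbb E|C\cap T|\le a'j$.

So with conditional probability at least $1/2$, at least $j/2$ of the balls meet $T$ and $|C\cap T|\le4a'j$. In that case at least $j/4$ of the balls contain a vertex of $T\setminus C$, and hence
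$$\lambda(C,T\setminus C)\ge j/4,\qquad |C|/M+|C\cap T|\le5a'j .$$
Apply Lemma 2.3 with $k=\lfloor j/(4K)\rfloor$ and $x=5a'j$, and average over $T$. Since $k\pi\ge j\pi/(5K)\ge2x$, Chernoff's bound gives
$$\mathbb P\big(C_u(v)\text{ is long and }|C_u(v)|\le aN\big)\le4e^{-j\pi/(40K)}.$$
Finally, $j\ge N/\log^3N$, so we may sum over $v$. □

PROOF OF NECESSITY IN THEOREM 1.1. Take $p_n$ from Lemma 5.1. If $A$ is bounded, every long component has at least $\ell\ge aN$ vertices for a constant $a>0$, and we are done.

Otherwise pass to a subsequence with $p_n\to p$. Since $\theta(p)>0$, Theorem B gives $p>p_c$. Apply Lemma 5.2 with any $q\in(p_c,p)$. Along the subsequence,
$$\mathbb P_{p_n}(L_2\ge aN)\ge\rho-o(1).\qquad\square$$

## 6. Concluding remarks

Theorem 1.2(i) also proves Conjecture 5.2 of [2] for sequences satisfying (1). Suppose that a given vertex lies in a component of diameter at least $D/2$ with probability greater than $\delta$, for every $n$. Then every subsequential local limit has $\theta(p)\ge\delta$, and so $L_1\ge\delta N/2$ with probability tending to 1.

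Our bounds on $L_2$ are quantitative only for $p$ bounded away from $p_c$ from above. Near $p_c$ we obtain $L_2=o(N)$ with no rate, because Theorem B supplies none. For expanders, Theorem 2.8 of [2] gives a power saving at every $p$, and the results here do not improve it inside the critical window. The following common extension for transitive graphs seems plausible, but we have not been able to prove it.

**CONJECTURE 6.1.** For all $\Delta$ and $\varepsilon>0$ there is $\delta>0$ such that transitive graphs of degree at most $\Delta$ and diameter at most $N^{1-\varepsilon}$ satisfy $\sup_p\mathbb P_p(L_2\ge N^{1-\delta})\to0$ as $N\to\infty$.
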